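\documentclass{article}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[utf8]{inputenc}

\newcommand{\norm}{{\mathcal{N}}}
\newcommand{\calA}{{\mathcal{A}}}
\newcommand{\calE}{{\mathcal{E}}}
\newcommand{\calG}{{\mathcal{G}}}
\newcommand{\calO}{{\mathcal{O}}}
\newcommand{\calS}{{\mathcal{S}}}
\newcommand{\calY}{{\mathcal{Y}}}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\F}{{\mathbb{F}}}
\newcommand{\PP}{{\mathbb{P}}}
\newcommand{\Q}{{\mathbb{Q}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\height}{\mathrm{h}}
\newcommand{\gerp}{{\mathfrak{p}}}
\DeclareMathOperator{\logast}{log^\ast\!}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
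\numberwithin{equation}{section}

\title{Stewart's theorem in every degree,\\ uniformly and with exponent $2-o(1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $\gamma$ be an algebraic number of degree $d$, neither zero nor a root of unity. We show that for $n\ge\exp(1000d^2)$ some primitive divisor of $\gamma^n-1$ lies above a rational prime $p\ge n^{2-o(1)}$, where the $o(1)$ is explicit and depends only on $n$ and $d$. Stewart's method gives $n^{1+o(1)}$ for $d\le2$, and Bilu, Gun and Hong left the case $d\ge3$ open. The main step is a bound for $\nu_\gerp(\gamma^n-1)$ that is uniform both in the prime $\gerp$ and in the number field of given degree.
\end{abstract}

{\footnotesize
\tableofcontents
}

\section{Introduction}
\label{sintro}

Let $\gamma$ be an algebraic number of degree $d$, neither $0$ nor a root of unity, and let $K=\Q(\gamma)$. A prime $\gerp$ of $K$ is a \emph{primitive divisor} of $\gamma^n-1$ if $\gamma$ is a $\gerp$-adic unit of order exactly $n$ modulo $\gerp$. We write $\norm\gerp$ for the absolute norm of $\gerp$, and $p$ for the rational prime below it.

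Stewart \cite{St13} settled the conjecture of Erd\H os that the largest prime factor of $2^n-1$, divided by $n$, tends to infinity. With the later additions of Bilu, Gun and Hong \cite{BGH22} and of Hong \cite{Ho22}, his theorem reads as follows.

\begin{theorem}
\label{thold}
There is an absolute constant $c>0$ such that, if $d\le2$ and $n$ is large enough in terms of $K$, then some prime $\gerp$ of $K$ satisfies $\nu_\gerp(\gamma^n-1)\ge1$ and
$$
p\ge n\exp\left(c\frac{\log n}{\log\log n}\right).
$$
\end{theorem}

Three questions remain after this theorem.

\begin{description}
\item[(degree)]
Is anything similar true for $d\ge3$? This is the open problem of \cite[Remark~9.1]{BGH22}. It is worded there with $\norm\gerp$ in place of $p$; we treat the stronger form with $p$, as Hong does for $d=2$.

\item[(size)]
Can $n^{1+o(1)}$ be raised to $n^{2-o(1)}$? For $a^n-b^n$, Stewart \cite{St77} conjectured a lower bound of order $\varphi(n)^2$. Murty and Wong \cite{MW02} deduced $n^{2-\varepsilon}$ from the $abc$ conjecture, and Jaswal \cite{Ja26} recently obtained $n^{3/2-\varepsilon}$ unconditionally for almost all $n$.

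\item[(uniformity)]
Can the threshold for $n$ be made independent of the field? For $d=2$ the threshold in \cite{BGH22} is doubly exponential in the discriminant of $K$.
\end{description}

We answer all three in the affirmative. Let $\omega(n)$ be the number of distinct prime factors of $n$.

\begin{theorem}
\label{thmain}
Let $\gamma$ be a non-zero algebraic number of degree $d$, not a root of unity. For every $n\ge\exp(1000d^2)$ the number $\gamma^n-1$ has a primitive divisor lying above a rational prime
$$
p\ge\frac{n^2}{d^{\omega(n)}(320d^3\log n)^{d+4}}.
$$
In particular, $p\ge n^{2-\varepsilon}$ once $n$ exceeds an effective bound depending only on $d$ and $\varepsilon>0$.
\end{theorem}

Here is what this means for sequences of rational integers.

\begin{corollary}
\label{cseq}
\begin{enumerate}
\item\label{ilucas}
For $n\ge\exp(4000)$, the $n$th term of every non-degenerate Lucas or Lehmer sequence has a prime factor $p\ge n^2/(2560\log n)^6$.

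\item\label{ipierce}
Let $\gamma_1,\ldots,\gamma_d$ be the roots of a monic polynomial in $\Z[X]$, none of them $0$ or a root of unity. For $n\ge\exp(1000d^2)$, the integer $\prod_i(\gamma_i^n-1)$ has a prime factor satisfying the bound of Theorem~\ref{thmain}.
\end{enumerate}
\end{corollary}

For instance, item~\ref{ipierce} applies with $d=2g$ to $\#A(\F_{q^n})$, for every abelian variety $A$ of dimension $g$ over every finite field $\F_q$. For $g=1$ a bound of the shape of Theorem~\ref{thold} was proved in \cite{BHL21}.

Theorem~\ref{thmain} follows by counting primes from a lower bound for the product of the primitive divisors.

\begin{theorem}
\label{thrad}
Under the hypotheses of Theorem~\ref{thmain},
$$
\sum_{\gerp}\log\norm\gerp\ge\frac{d\,\varphi(n)}{2(320d^3\log n)^{d+2}},
$$
where $\gerp$ runs over the distinct primitive divisors of $\gamma^n-1$.
\end{theorem}

Behind both theorems stands the following estimate. Here $\height(\cdot)$ is the absolute logarithmic height and $\logast x=\max\{1,\log x\}$.

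\begin{theorem}
\label{thord}
Let $\gamma$ be a non-zero algebraic number of degree $d$, not a root of unity. For every prime $\gerp$ of $\Q(\gamma)$ and every positive integer $n$,
$$
\nu_\gerp(\gamma^n-1)\le\bigl(320d^3\logast\min\{n,\norm\gerp\}\bigr)^{d+2}\height(\gamma)+\nu_\gerp(n).
$$
\end{theorem}

The corresponding bound \cite[Theorem~1.4]{BGH22}, which rests on Yu's estimate \cite{Yu13} for $p$-adic logarithmic forms, carries a factor $\norm\gerp^{1-o(1)}$. It improves on the trivial estimate only if $\norm\gerp\le n^{1+o(1)}$. This is what limits the exponent in Theorem~\ref{thold}, and it is also why primes of higher residue degree caused trouble.

\begin{remark}
\begin{enumerate}
\item
The sum in Theorem~\ref{thrad} never exceeds $d(n\height(\gamma)+\log2)$. Thus, for fixed $\gamma$, that theorem is optimal up to a power of $\log n$.

\item
We do not prove Stewart's conjectured bound of order $\varphi(n)^2$. Corollary~\ref{cseq} misses it by a power of $\log n$.

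\item
Some dependence on $d$ is necessary in Theorem~\ref{thord}. Indeed, the number $\gamma=(1+2^n)^{1/n}$ has bounded height, while $\gamma^n-1=2^n$.
\end{enumerate}
\end{remark}

The proof of Theorem~\ref{thord} makes no use of logarithmic forms. It starts from an idea in the recent work of Zhang \cite{Zh26} and Pasten \cite{Pa26} on subexponential bounds in the $abc$ problem; we know Zhang's argument only through Pasten's paper. Pasten represents certain residues by integers somewhat smaller than the modulus. He then builds a determinant in many variables in which the size of these integers is offset by a congruence. We also use interpolation determinants in the sense of Laurent \cite{La94}, and invariance under roots of unity as in Bombieri's equivariant Thue--Siegel method \cite{Bo93}. The use of symmetric powers of a semistable bundle is modelled on the arithmetic Bogomolov inequality \cite{Mo94,So94}; see \cite{FW94} for semistability in Diophantine approximation.

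Two further steps are needed. First, Pasten's inequality \cite[Lemma~3.1]{Pa26} has an error term exponential in the number of variables. Ours is logarithmic, so that we can work with about $n$ variables. Second, the gain is only a factor $2$ against a modulus $p$. It would be lost to the discriminant if we lifted residues to $K$, and it would also be lost if we used only one place above $p$. We therefore lift \emph{traces} of residues to $\Z$, and we interpolate at products of \emph{all the conjugates} of $\gamma$. Then the same rational integers produce a congruence at every place above $p$.

\paragraph{Plan of the article}
Section~\ref{sineq} states a height inequality, which takes the place of Yu's theorem. It is proved in Sections~\ref{sinterp}--\ref{sproofineq}, and Theorem~\ref{thord} is derived from it in Section~\ref{sord}. Section~\ref{scyc} quotes the facts on cyclotomic values that we need. The remaining results are proved in Sections~\ref{srad} and~\ref{smain}.

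\section{Notation and preliminaries}
\label{sprelim}

The valuation $\nu_\gerp$ of a number field has value group $\Z$. We write $\bar\Z_p$ for the valuation ring of $\bar\Q_p$, and normalize $|p|_p=p^{-1}$ and $\ord p=1$. The group of $n$th roots of unity is $\mu_n$. The Euclidean norm is $\|\cdot\|$, and $\log^+=\max\{\log,0\}$.

For a non-zero element $\alpha$ of a number field $K$ of degree $d$ we have
\begin{equation}
\label{eheight}
d\,\height(\alpha)=\sum_{\sigma:K\hookrightarrow\C}\log^+\frac1{|\alpha^\sigma|}+\sum_\gerp\max\{0,\nu_\gerp(\alpha)\}\log\norm\gerp.
\end{equation}
If $\gamma\ne0$ has degree $d$ and is not a root of unity, then $d\,\height(\gamma)\ge\frac14(\logast d)^{-3}$; see \cite[Lemma~4.2]{BGH22}, which is based on \cite{Vo96}. In particular,
\begin{equation}
\label{elow}
4d^3\height(\gamma)\ge1.
\end{equation}
From \cite[Th\'eor\`eme~11]{Ro83} and \cite[Theorem~15]{RS62} we take the estimates
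\begin{equation}
\label{earith}
\omega(n)\le1.4\frac{\log n}{\log\log n},\qquad \varphi(n)\ge\frac{n}{2\log\log n}\qquad(n\ge10^{20}).
\end{equation}

The Mahler measure $\mathrm M(F)$ of $F\in\C[x_1,\ldots,x_k]$ is the geometric mean of $|F|$ on the torus $|x_1|=\cdots=|x_k|=1$. It is multiplicative, and it equals $1$ for $x_i$ and for $x_i^n-x_{i'}^n$. Mahler's bound for the coefficients \cite{Ma62} gives, at every point of $\C^k$,
\begin{equation}
\label{emahler}
|F(x_1,\ldots,x_k)|\le\mathrm M(F)\prod_{i}(1+|x_i|)^{\deg_{x_i}F}.
\end{equation}

A vector bundle on a smooth projective complex curve has \emph{slope} equal to its degree divided by its rank. It is \emph{semistable} if no subsheaf has larger slope. We use three standard facts; for the first two see \cite[Section~6.4]{La04}.
\begin{itemize}
\item
Among the subsheaves of maximal slope of a bundle there is a unique largest one.
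\item
Symmetric powers of a semistable bundle are semistable.
\item
Every vector bundle on $\PP^1$ is a direct sum of line bundles.
\end{itemize}

\section{A height inequality}
\label{sineq}

The following data are fixed until the end of Section~\ref{sproofineq}:
\begin{itemize}
\item
positive integers $n,S,\delta$ and a prime number $p\nmid n$;
\item
a set $J\subset\{0,\ldots,n-1\}$ of cardinality $m$, and integers $c_j$ for $j\in J$;
\item
non-zero elements $\alpha_1,\ldots,\alpha_k$ of a number field $L$, with $\alpha_1^n,\ldots,\alpha_k^n$ pairwise distinct;
\item
integers $r_1,\ldots,r_k$ with $1\le r_i\le S+1$.
\end{itemize}
We write $c^a$ for the vector $(c_j^a)_{j\in J}$, with $0^0=1$. A root of unity $\zeta\in\mu_n$ acts on vectors by
$$
\zeta*(v_j)_{j\in J}=(\zeta^jv_j)_{j\in J}.
$$
Put $\calA=\{(i,a):1\le i\le k,\ 0\le a<r_i\}$ and
$$
\theta_a=\frac{2S-a}{\delta}\quad(0\le a\le S),\qquad W_i=\sum_{a<r_i}\theta_a,\qquad W=\sum_iW_i.
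$$

\begin{theorem}
\label{thineq}
Assume the following.
\begin{description}
\item[(H1)]
$\#\calA<m$ and $W\le m/n$.

\item[(H2)]
No integer occurs more than $m/(S+1)$ times among the $c_j$.

\item[(H3)]
For every embedding $L\hookrightarrow\bar\Q_p$ there are an equivalence relation $\sim$ on $\{1,\ldots,k\}$ and $\zeta_1,\ldots,\zeta_k\in\mu_n\subset\bar\Q_p$ with two properties. First,
$$
\frac{\zeta_i\alpha_i}{\zeta_{i'}\alpha_{i'}}\in1+p^\delta\bar\Z_p\qquad\text{whenever } i\sim i'.
$$
Second, for every $(i,a)\in\calA$ the vector $\zeta_i*c^a$ is congruent modulo $p^a$ to a $\bar\Z_p$-linear combination of the vectors $\zeta_{i'}*c^{a'}$ with $(i',a')\in\calA$, $i'\sim i$ and $a'<a$.
\end{description}
Then, with $H=\max_i\height(\alpha_i)$, we have
\begin{equation}
\label{eineq}
\sum_{(i,a)\in\calA}\theta_a\bigl(a\log p-\log\|c^a\|\bigr)\le W^2\Bigl(\log n+2+\frac nm(H+\log2)\Bigr).
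\end{equation}
\end{theorem}

The left side of~\eqref{eineq} is linear in the weights $\theta_a$, and the right side is quadratic. If the left side is positive, the weights cannot be too small, and this bounds $\delta$ from above. It is essential that $nH$, which bounds the height of $\alpha_i^n$, appears divided by $m$.

\section{Interpolation}
\label{sinterp}

Let $D$ be a large integer. Let $\calY$ be the set of $m$-tuples of non-negative integers with sum $D$, and put
$$
R=\#\calY,\qquad T=\lceil DW/m\rceil+k.
$$
The elements of $\calY$ serve as exponents for two sets of variables, $Y=(Y_j)_{j\in J}$ and $t=(t_0,\ldots,t_{m-1})$. We call a monomial $X^bY^y$ \emph{admissible} if
$$
y\in\calY,\qquad 0\le b<nT,\qquad b+\sum_{j\in J}jy_j\equiv0\pmod n.
$$
The congruence says that the monomial is invariant under $(X,Y)\mapsto(\zeta X,\zeta*Y)$ for all $\zeta\in\mu_n$. There are $RT$ admissible monomials.

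For $1\le i\le k$ and $y\in\calY$ set
$$
\theta^{(i)}=(\theta_0,\ldots,\theta_{r_i-1},0,\ldots,0)\in\R^m,\qquad \ell_i(y)=\lceil\theta^{(i)}\cdot y\rceil.
$$
Given scalars $x_1,\ldots,x_k$ and $m\times m$ matrices $g_1,\ldots,g_k$, we form a matrix $M(x,g)$. Its columns are indexed by the admissible monomials $F$. Its rows are indexed by the triples $(i,y,l)$ with $y\in\calY$ and $0\le l<\ell_i(y)$. The entry is
\begin{equation}
\label{eentry}
\text{the coefficient of $\tau^lt^y$ in } F\bigl(x_i(1+\tau),g_it\bigr).
\end{equation}
The matrix does not change if one pair $(x_i,g_i)$ is replaced by $(\zeta x_i,\zeta*g_i)$, where $\zeta\in\mu_n$ acts on each column of $g_i$.

By (H2) the $c_j$ take at least $S+1$ values, so $c^0,\ldots,c^S$ are linearly independent.

\begin{proposition}
\label{pinterp}
Let $x_i=\alpha_i$ for all $i$, and let all the $g_i$ equal an invertible rational matrix $g$ whose first columns are $c^0,\ldots,c^S$. Then the rows of $M(x,g)$ are linearly independent.
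\end{proposition}

To prove this, embed $L$ in $\C$, and let $\Sigma\subset\PP^1$ be the set of the $nk$ distinct points $\zeta\alpha_i$. Let $\pi:\mathcal C\to\PP^1$ be the smooth projective cyclic cover of degree $\delta$ given by
$$
u^\delta=\prod_i(X^n-\alpha_i^n).
$$
Above each point of $\Sigma$ lies a single point, at which $u$ is a local parameter.

Let $V$ be the space of complex linear forms in $Y$. Define $\calE\subset\calO_{\mathcal C}\otimes V$ as the sheaf of those $\phi$ for which, at the point above each $\zeta\alpha_i$,
\begin{equation}
\label{econd}
\phi(\zeta*c^a)\equiv0\pmod{u^{\delta\theta_a}}\qquad(0\le a<r_i).
\end{equation}
It is a vector bundle of rank $m$ and degree $-\delta nW$.

\begin{lemma}
\label{lss}
The bundle $\calE$ is semistable.
\end{lemma}

\begin{proof}
The group $\mu_\delta\times\mu_n$ acts by $(u,X,Y)\mapsto(\varepsilon u,\zeta X,\zeta*Y)$ and preserves $\calE$. Hence it preserves the largest subsheaf $\calE'$ of maximal slope. Let $\rho$ be the rank of $\calE'$. By Galois descent for $\mu_\delta$, the generic fibre of $\calE'$ is defined over $\C(X)$. So there is a $\mu_n$-stable subbundle $\calG\subset\calO_{\PP^1}\otimes V$ of rank $\rho$ with $\calE'\subset\calE\cap\pi^*\calG$.

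The bundle $\calG$ is a sum of line bundles of non-positive degrees. Thus, if the space $G_0=H^0(\calG)\subset V$ has dimension $\rho_0$, then $\deg\calG\le-(\rho-\rho_0)$. This space is $\mu_n$-stable, and the characters $\zeta\mapsto\zeta^j$ are distinct for $j\in J$. Hence $G_0$ is spanned by the $Y_j$ with $j$ in a set $J_0$ of cardinality $\rho_0$.

By (H2), the $c_j$ with $j\in J_0$ take at least $(S+1)\rho_0/m$ values. Therefore, for $r\le S+1$, the Vandermonde matrix $(c_j^a)_{j\in J_0,\,0\le a<r}$ has rank at least $r\rho_0/m$.

Now impose~\eqref{econd} on a local section $\sum_l\phi_lu^l$ with $\phi_l\in G_0$. The form $\phi_l$ must vanish at $\zeta*c^a$ for all $a<r_i$ with $\delta\theta_a>l$. These $a$ form an initial segment, and the lengths of the segments, summed over $l\ge0$, give $\delta W_i$. So there are at least $\delta W_i\rho_0/m$ independent conditions above $\zeta\alpha_i$. Since $\pi^*\calG$ contains $\calO_{\mathcal C}\otimes G_0$, we obtain
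$$
\deg\calE'\le\delta\deg\calG-\frac{\delta nW}{m}\rho_0\le-\delta(\rho-\rho_0)-\frac{\delta nW}{m}\rho_0\le-\frac{\delta nW}{m}\rho,
$$
where the last step uses $nW/m\le1$. Thus the slope of $\calE'$ does not exceed that of $\calE$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pinterp}]
Let $\calS\subset\calO_{\PP^1}\otimes\Sym^DV$ be the sheaf of those $F$ for which the coefficient of $t^y$ in $F(X,(\zeta*g)t)$ vanishes to order at least $\ell_i(y)$ at $X=\zeta\alpha_i$, for all $\zeta$, $i$ and $y$. Sections of $\Sym^D\calE$ are described by divisibility of the same coefficient by $u^{\delta\theta^{(i)}\cdot y}$. Since $\theta^{(i)}\cdot y\ge\ell_i(y)-1$, we have an inclusion of bundles of equal rank
$$
\Sym^D\calE\subset\pi^*\bigl(\calS(\Sigma)\bigr).
$$
If $\calO(e)$ is a direct summand of $\calS$, we get a non-zero map $\Sym^D\calE\to\pi^*\calO(e+nk)$. By Lemma~\ref{lss}, its source is semistable of slope $-D\delta nW/m$. Hence $e+nk\ge-DnW/m$, and so $e\ge-nT$. It follows that $H^1\bigl(\calS(nT-1)\bigr)=0$.

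Consequently, there is a polynomial $F$, of degree less than $nT$ in $X$ and homogeneous of degree $D$ in $Y$, with arbitrarily prescribed coefficients~\eqref{eentry} at all the pairs $(\zeta\alpha_i,\zeta*g)$. Prescribe any values for $\zeta=1$, and zeros for $\zeta\ne1$. Then $\sum_\zeta F(\zeta X,\zeta*Y)$ is a combination of admissible monomials with the prescribed values at the pairs $(\alpha_i,g)$.
\end{proof}

\section{The auxiliary polynomial}
\label{saux}

From now on $D\to\infty$, all other data being fixed. Put
$$
Z=\frac{RD^2}{m(m+1)},
$$
and note that $RD\log D=o(Z)$. Over $\calY$, the mean of $y_a$ is $D/m$. The mean of $y_ay_{a'}$ for $a\ne a'$ is $D(D-1)/(m(m+1))$, and that of $y_a(y_a-1)$ is twice as large. Hence, for fixed $\lambda,\lambda'\in\R^m$,
\begin{equation}
\label{emoment}
\sum_{y\in\calY}(\lambda\cdot y)(\lambda'\cdot y)=Z\Bigl(\sum_a\lambda_a\sum_a\lambda'_a+\lambda\cdot\lambda'\Bigr)+o(Z).
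\end{equation}
Rounding the factors on the left to integers changes the sum by $O(RD)$. The number of rows of $M(x,g)$ with first index $i$ is
\begin{equation}
\label{erows}
M_i=\sum_y\ell_i(y)=RDW_i/m+O(R).
\end{equation}

Choose a maximal minor of $M(x,g)$ that does not vanish at the point of Proposition~\ref{pinterp}. It uses all the rows. We regard it as a polynomial $\Delta(x,g)$, with integer coefficients, in the $x_i$ and the entries of the $g_i$. For $(i,a)\in\calA$ let $v_{ia}$ be the column of $g_i$ with index $a$, the numbering starting at $0$.

\begin{proposition}
\label{pfactor}
There are non-negative integers $e_i$, $B_i$, $E_{ii'}$ and a polynomial $\Psi(x,v)$ with integer coefficients, involving only the $x_i$ and the $v_{ia}$, such that
\begin{equation}
\label{efactor}
\Delta(x,g)=\Psi(x,v)\prod_ix_i^{e_i}(\det g_i)^{B_i}\prod_{i<i'}(x_i^n-x_{i'}^n)^{E_{ii'}},
\end{equation}
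and the following hold.
\begin{enumerate}
\item\label{iexp}
$B_i=ZW_i+o(Z)$ and $E_{ii'}=ZW_iW_{i'}+o(Z)$.

\item\label{itri}
Replacing $g_i$ by $g_iq$, with $q$ invertible and upper triangular, multiplies $\Psi$ by $\prod_{a<r_i}q_{aa}^{A_{ia}}$, where $A_{ia}=Z\theta_a+o(Z)$.

\item\label{izeta}
Replacing $(x_i,g_i)$ by $(\zeta x_i,\zeta*g_i)$, with $\zeta\in\mu_n$, multiplies $\Psi$ by a root of unity.

\item\label{ideg}
$\deg_{x_i}\Psi\le(n/m)ZW_iW+o(Z)$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{The factors $\det g_i$.}
Consider the group of invertible matrices $q$ that are upper triangular outside the lower right block of size $m-r_i$. For such $q$, the polynomial $(qt)^{y'}$ involves only monomials $t^y$ with $\theta^{(i)}\cdot y\le\theta^{(i)}\cdot y'$. When $g_i$ is replaced by $g_iq$, the row $(i,y,l)$ therefore becomes a linear combination of rows $(i,y',l)$ with $\ell_i(y')\ge\ell_i(y)$. All of these rows are present. Hence $\Delta$ is multiplied by an algebraic character of the group.

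Such a character is determined by its values on diagonal matrices. There the exponent of $q_{aa}$ is
$$
\sum_y\ell_i(y)y_a=Z\bigl(W_i+\theta^{(i)}_a\bigr)+o(Z),
$$
by~\eqref{emoment}. It has the same value $B_i$ for all $a\ge r_i$; for $a<r_i$ write it as $B_i+A_{ia}$. The character is then $(\det q)^{B_i}\prod_{a<r_i}q_{aa}^{A_{ia}}$.

It follows that the rational function $\Delta_1=\Delta/\prod_i(\det g_i)^{B_i}$ does not depend on how the $v_{ia}$ are completed to invertible matrices $g_i$. Each $\det g_i$ is irreducible and involves the last column of $g_i$, so it cannot remain in the denominator. By Gauss's lemma, $\Delta_1\in\Z[x,v]$. This polynomial has properties~\ref{itri} and~\ref{izeta}.

\emph{The factors $x_i^n-x_{i'}^n$.}
Let $i\ne i'$. By (H1), the $r_i+r_{i'}$ generic vectors $v_{ia}$, $v_{i'a'}$ extend to a basis over the field $\Q(v)$. We may compute $\Delta_1$ with $g_i$ and $g_{i'}$ being two orderings of this one basis. In this basis the two weight vectors become $\lambda$ and $\lambda'$, with disjoint supports and with sums $W_i$ and $W_{i'}$.

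Group the rows with first index $i$ or $i'$ according to the monomial $t^y$, written in the common basis. Up to powers of $x_i$ and $x_{i'}$, the rows of one group record the first $\ell=\lceil\lambda\cdot y\rceil$ Taylor coefficients at $x_i$, and the first $\ell'=\lceil\lambda'\cdot y\rceil$ at $x_{i'}$, of one polynomial in $X$ for each column. Reduce these polynomials modulo $(X-x_i)^\ell(X-x_{i'})^{\ell'}$. This shows that every maximal minor of the group is divisible by the confluent Vandermonde determinant $\pm(x_i-x_{i'})^{\ell\ell'}$. By Laplace expansion, $(x_i-x_{i'})^{E_{ii'}}$ divides $\Delta_1$, where
$$
E_{ii'}=\sum_y\lceil\lambda\cdot y\rceil\lceil\lambda'\cdot y\rceil=ZW_iW_{i'}+o(Z).
$$
By property~\ref{izeta} the same holds for each $x_i-\zeta x_{i'}$. These linear forms are pairwise coprime, so $\prod_{i<i'}(x_i^n-x_{i'}^n)^{E_{ii'}}$ divides $\Delta_1$ in $\Z[x,v]$. We define $\Psi$ as the quotient, divided further by the highest possible power of each $x_i$. This gives~\eqref{efactor} and properties \ref{iexp}--\ref{izeta}.

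\emph{The degree.}
Call the difference between the highest and the lowest exponent of $x_i$ in a non-zero polynomial its \emph{width}. Width is additive in products. Each exponent of $x_i$ in $\Delta$ is the sum of the $X$-exponents of $M_i$ distinct admissible monomials. If the $X$-exponents of all $RT$ admissible monomials are listed in increasing order, the $s$th one is $ns/R+O(1)$. So, by~\eqref{erows}, the width of $\Delta$ is at most
$$
\frac nRM_i(RT-M_i)+O(M_i)=n\,\frac{m+1}{m}\,ZW_i(W-W_i)+o(Z).
$$
The last product in~\eqref{efactor} has width $nZW_i(W-W_i)+o(Z)$. Subtracting, we obtain property~\ref{ideg}.
\end{proof}

\section{Proof of Theorem~\ref{thineq}}
\label{sproofineq}

Let $\psi\in L$ be the value of $\Psi$ at $x_i=\alpha_i$, $v_{ia}=c^a$. By the choice of the minor, $\psi\ne0$. Write $d_i=\deg_{x_i}\Psi$. We estimate $\psi$ at every place.

\begin{lemma}
\label{larch}
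For every embedding $L\hookrightarrow\C$,
$$
\log|\psi|\le Z\sum_{(i,a)\in\calA}\theta_a\log\|c^a\|+ZW^2(\log n+2)+\sum_id_i\bigl(\log^+|\alpha_i|+\log2\bigr)+o(Z).
$$
\end{lemma}

\begin{proof}
We first bound $\Delta(x,g)$ when all $|x_i|=1$ and all $g_i$ are unitary. Write $y!=\prod_ay_a!$. The monomials $Y^y/\sqrt{y!}$ are orthonormal for the Gaussian measure on $\C^m$, which is unitarily invariant. Hence the coefficient of $t^y$ in $(g_it)^{y'}$ has absolute value at most $\sqrt{y'!/y!}$. Also
$$
\binom bl\le n^l(1+1/n)^b\le n^le^T\qquad(0\le b<nT).
$$
So the entry in row $(i,y,l)$ and column $X^bY^{y'}$ is at most $n^le^T\sqrt{y'!/y!}$ in absolute value.

Let $N_0=\sum_iM_i$ be the size of the minor. Each $y'$ occurs in at most $T$ columns, so expanding the determinant gives
$$
\log|\Delta|\le\log N_0!+N_0T+\frac{\log n}2\sum_{i,y}\ell_i(y)^2+\frac12\sum_y\Bigl(T-\sum_i\ell_i(y)\Bigr)\log y!.
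$$
The first term is $O(RD\log D)$. By symmetry in the coordinates of $y$,
$$
\sum_y\sum_i(\theta^{(i)}\cdot y)\log y!=\frac{DW}m\sum_y\log y!,
$$
so the last term is $O(RD\log D)$ as well. By~\eqref{emoment} and~\eqref{erows}, both $N_0T$ and $\sum_{i,y}\ell_i(y)^2$ are at most $2ZW^2+o(Z)$. Therefore
\begin{equation}
\label{eunitary}
\log|\Delta(x,g)|\le ZW^2(\log n+2)+o(Z).
\end{equation}

Fix the unitary matrices $g_i$. By~\eqref{efactor}, $\Delta$ and $\Psi$ have the same Mahler measure as polynomials in $x$, and~\eqref{eunitary} bounds its logarithm. By Gram--Schmidt, $c^0,\ldots,c^S$ are the first columns of a product $gq$, with $g$ unitary and $q$ invertible upper triangular, where $0<q_{aa}\le\|c^a\|$ for $a\le S$. The lemma now follows from item~\ref{itri} of Proposition~\ref{pfactor} and from~\eqref{emahler}.
\end{proof}

\begin{lemma}
\label{lpadic}
For every embedding $L\hookrightarrow\bar\Q_p$,
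$$
\log|\psi|_p\le-Z\log p\sum_{(i,a)\in\calA}a\theta_a+\sum_id_i\log^+|\alpha_i|_p+o(Z).
$$
\end{lemma}

\begin{proof}
Take $\sim$ and the $\zeta_i$ from (H3), and call the equivalence classes \emph{clusters}. By item~\ref{izeta} of Proposition~\ref{pfactor}, we may evaluate $\Psi$ at $x_i=\zeta_i\alpha_i$, $v_{ia}=\zeta_i*c^a$. For $i$ in a cluster $C$, hypothesis (H3) lets us write
\begin{equation}
\label{eparam}
x_i=\xi_C(1+p^\delta s_i),\qquad v_{ia}=p^au_{ia}+\sum_{i'\in C,\ a'<a}\kappa_{ia}^{i'a'}v_{i'a'},
\end{equation}
where the $s_i$, the $\kappa_{ia}^{i'a'}$ and the coordinates of the $u_{ia}$ lie in $\bar\Z_p$.

Keep the $\kappa_{ia}^{i'a'}$, but regard the $\xi_C$, the $s_i$ and the coordinates of the $u_{ia}$ as independent indeterminates, and define $x$ and $v$ by~\eqref{eparam}. Then $\Psi(x,v)$ is a polynomial in these indeterminates, of degree at most $\sum_{i\in C}d_i$ in $\xi_C$. Extend $\ord$ to their field of rational functions by the Gauss rule: the order of a polynomial is the least order of a coefficient. It suffices to prove that
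\begin{equation}
\label{egoal}
\ord\Psi(x,v)\ge Z\sum_{(i,a)\in\calA}a\theta_a+o(Z).
\end{equation}
Let $\calO$ be the valuation ring. The $x_i$ are now units of $\calO$. For $i\ne i'$, the order of $x_i^n-x_{i'}^n$ is $0$ if $i\not\sim i'$, and it is $\delta$ if $i\sim i'$, because $p\nmid n$.

Fix a cluster $C$, and put
$$
W_C=\sum_{i\in C}W_i,\qquad P_C=\sum_{i\in C}W_i^2,\qquad Q_C=\sum_{i\in C}\sum_{a<r_i}\theta_a^2,\qquad M_C=\sum_{i\in C}M_i.
$$
The $u_{ia}$ with $i\in C$ are fewer than $m$ generic vectors, so they extend to a basis $u_0,\ldots,u_{m-1}$ of $\calO^J$. Put $\lambda_e=\theta_a$ if $u_e=u_{ia}$, and $\lambda_e=0$ for the added vectors. Let $g_C$ be the matrix with columns $p^{2S-\delta\lambda_e}u_e$. Since $2S-\delta\theta_a=a$, the vectors $p^au_{ia}$ are among these columns. By~\eqref{eparam}, replacing them by the $v_{ia}$ is a unitriangular change of basis over $\calO$. For $i\in C$ we may therefore choose the completion $g_i$ so that
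$$
g_i\in g_C\,\mathrm{GL}_m(\calO),\qquad \ord\det g_i=2Sm-\delta W_C.
$$
With this choice, the factors other than $\Psi$ in~\eqref{efactor} have total order
\begin{equation}
\label{eknown}
Z\sum_C\Bigl(W_C(2Sm-\delta W_C)+\frac\delta2(W_C^2-P_C)\Bigr)+o(Z).
\end{equation}

We now bound $\ord\Delta$ from below. For an admissible monomial $F$ put
$$
G_F(s,t)=F\bigl(\xi_C(1+p^\delta s),g_Ct\bigr).
$$
The coefficient of $s^bt^y$ in $G_F$ has order at least $2SD+\delta(b-\lambda\cdot y)$. For $i\in C$ we have
$$
F\bigl(x_i(1+\tau),g_it\bigr)=G_F\bigl(s_i+p^{-\delta}(1+p^\delta s_i)\tau,\ g_C^{-1}g_it\bigr).
$$
Thus $p^{\delta l}$ times the entry in row $(i,y,l)$ is an $\calO$-linear combination of the coefficients of $G_F$, and the combination does not depend on $F$. By the Cauchy--Binet formula, every maximal minor of the $M_C$ rows belonging to $C$ has order at least
\begin{equation}
\label{ecb}
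2SDM_C+\delta\min_{\mathcal B}\sum_{(b,y)\in\mathcal B}(b-\lambda\cdot y)-\delta\sum_{i\in C}\sum_y\sum_{l<\ell_i(y)}l,
\end{equation}
where $\mathcal B$ runs over the sets of $M_C$ distinct pairs $(b,y)\in\Z_{\ge0}\times\calY$.

The minimum is at least the sum of all possible negative terms. By~\eqref{emoment}, that sum is
$$
-\frac12\sum_y(\lambda\cdot y)^2+O(RD)=-\frac Z2(W_C^2+Q_C)+o(Z).
$$
Similarly, the triple sum in~\eqref{ecb} is $\frac Z2(P_C+Q_C)+o(Z)$. By~\eqref{erows}, we have $DM_C=Z(m+1)W_C+o(Z)$. Laplace expansion along the clusters now gives
$$
\ord\Delta\ge Z\sum_C\Bigl(2S(m+1)W_C-\frac\delta2(W_C^2+P_C)-\delta Q_C\Bigr)+o(Z).
$$
Subtracting~\eqref{eknown}, we find
$$
\ord\Psi\ge Z\sum_C(2SW_C-\delta Q_C)+o(Z)=Z\sum_{(i,a)\in\calA}\theta_a(2S-\delta\theta_a)+o(Z).
$$
This is~\eqref{egoal}.
\end{proof}

At every other finite place $w$ we have $\log|\psi|_w\le\sum_id_i\log^+|\alpha_i|_w$, because $\Psi$ and the vectors $c^a$ are integral. The product formula for $\psi$, with the two lemmas, gives
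$$
Z\sum_{(i,a)\in\calA}\theta_a\bigl(a\log p-\log\|c^a\|\bigr)\le ZW^2(\log n+2)+(H+\log2)\sum_id_i+o(Z).
$$
By item~\ref{ideg} of Proposition~\ref{pfactor}, $\sum_id_i\le(n/m)ZW^2+o(Z)$. Dividing by $Z$ and letting $D\to\infty$ proves Theorem~\ref{thineq}.

\section{Proof of Theorem~\ref{thord}}
\label{sord}

We begin with the essential case.

\begin{proposition}
\label{pcore}
Let $K$ be a number field of degree $d$, and let $\gamma\in K^\times$ not be a root of unity. Assume that the images $\gamma_1,\ldots,\gamma_d$ of $\gamma$ under the embeddings of $K$ in $\bar\Q$ generate a torsion-free group. Let $\gerp$ be a prime of $K$ such that $\gamma$ is a $\gerp$-adic unit of order exactly $n$ modulo $\gerp$. Then
$$
\nu_\gerp(\gamma^n-1)\le(160d\logast n)^{d+2}\max\{1,\height(\gamma)\}.
$$
\end{proposition}

\begin{proof}
Put $h^*=\max\{1,\height(\gamma)\}$ and
$$
S=\lceil6(d+2)\logast n\rceil,\qquad\text{so that}\qquad S+1\le20d\logast n.
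$$
By~\eqref{eheight} we have $\nu_\gerp(\gamma^n-1)\log2\le d(n\height(\gamma)+\log2)$, whence $\nu_\gerp(\gamma^n-1)\le3dnh^*$. This is enough if $n<(8(S+1))^{d+1}$. Assume therefore that $n\ge(8(S+1))^{d+1}$. Since $n$ divides $\norm\gerp-1$, we have $p\nmid n$ and $p^d>n$. In particular,
\begin{equation}
\label{ebig}
\min\{n,p\}\ge8(S+1).
\end{equation}
Let $\delta=\lfloor\nu_\gerp(\gamma^n-1)/\nu_\gerp(p)\rfloor$. We shall prove that
\begin{equation}
\label{edelta}
\delta\le72d(S+1)^{d+2}h^*.
\end{equation}
This implies the proposition, because $\nu_\gerp(\gamma^n-1)\le d(\delta+1)$ and $73d^2\le8^{d+2}$. We may assume that $\delta\ge20(S+1)^{d+2}$.

\medskip
\emph{The integers $c_j$.}
The completion $K_\gerp$ contains $\mu_n$, whose elements are distinct modulo $\gerp$. Hence $\gamma\equiv\eta\pmod{p^\delta}$ for a root of unity $\eta\in K_\gerp$ of order $n$. The field $E=\Q_p(\eta)$ is unramified over $\Q_p$. For $\kappa\in\calO_E$ and $0\le j<n$ define $c_j\in\Z$ by
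\begin{equation}
\label{ecj}
c_j\equiv\Tr_{E/\Q_p}(\kappa\eta^{-j})\pmod p,\qquad|c_j|<p/2.
\end{equation}
If $j\ne j'$, then $\eta^{-j}-\eta^{-j'}$ is a unit. So $c_j=c_{j'}$ for a proportion exactly $1/p$ of the classes $\kappa\bmod p$. We can therefore fix $\kappa$ for which at most $n+n^2/p$ ordered pairs $(j,j')$ have $c_j=c_{j'}$.

Let $J$ be the set of those $j$ whose value $c_j$ occurs at most $2(1+n/p)$ times. Then $m=\#J\ge n/2$. By~\eqref{ebig},
$$
2\Bigl(1+\frac np\Bigr)\le\frac n{2(S+1)}\le\frac m{S+1},
$$
so (H2) holds.

\medskip
\emph{The points $\alpha_i$.}
Let $L$ be the normal closure of $K$. Let $\alpha_1,\ldots,\alpha_k$ be the distinct numbers of the form
$$
\gamma_1^{s_1}\cdots\gamma_d^{s_d},\qquad s\in\Z_{\ge0}^d,\quad|s|=s_1+\cdots+s_d\le S.
$$
Their $n$th powers are distinct, since they lie in a torsion-free group, and their heights are at most $S\height(\gamma)$. Call the least $|s|$ in a representation of $\alpha_i$ its \emph{length}. Let $r_i$ be $S+1$ minus this length. Thus $(i,a)\in\calA$ exactly when $a\ge0$ and the length of $\alpha_i$ is at most $S-a$.

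With $N=\#\calA$ we have $N\le(S+1)^{d+1}<n/2\le m$ and
\begin{equation}
\label{eW}
W\le\frac{2SN}\delta\le\frac{2(S+1)^{d+2}}\delta\le\frac1{10}.
\end{equation}
So (H1) holds.

We also need to know that $a$ is large on average over $\calA$. Represent each $\alpha_i$ by the least possible $s$ in the graded lexicographic order. The set $\mathcal D$ of these vectors is stable under decreasing a coordinate. The set $\calA$ is in bijection with the set of triples $(s,a,b)$ such that $s\in\mathcal D$, $a,b\ge0$ and $|s|+a+b=S$.

Over these triples $a$ and $b$ have the same sum. Exchanging $s_l$ and $a$ maps the triples with $s_l>a$ injectively to triples with $s_l<a$, and it reverses the sign of $a-s_l$. So the sum of $s_l$ is at most that of $a$. It follows that $SN\le(d+2)\sum_{\calA}a$. Since $\theta_a\ge S/\delta$, we get
\begin{equation}
\label{emean}
\sum_{(i,a)\in\calA}a\theta_a\ge\frac{S^2N}{\delta(d+2)}\ge\frac{SW}{2(d+2)}.
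\end{equation}

\medskip
\emph{Verification of (H3).}
Embed $L$ in $\bar\Q_p$ in any way. Declare $i\sim i'$ if $\alpha_i/\alpha_{i'}\in\mu_n\cdot(1+p^\delta\bar\Z_p)$. Choose the $\zeta_i\in\mu_n$ so that $\zeta_i\alpha_i$ is constant modulo $1+p^\delta\bar\Z_p$ on each class.

Let $\phi_1,\ldots,\phi_f$ be the $\Q_p$-embeddings of $E$ in $\bar\Q_p$, each extended to $K_\gerp$, and put $\eta_l=\phi_l(\eta)$. Each $\phi_l(\gamma)$ is one of $\gamma_1,\ldots,\gamma_d$, and it lies in $\eta_l(1+p^\delta\bar\Z_p)$. Let $(i,a)\in\calA$. By~\eqref{ecj},
$$
\zeta_i^j\Bigl(c_j-\sum_{l=1}^f\phi_l(\kappa)\eta_l^{-j}\Bigr)^a\equiv0\pmod{p^a}\qquad(j\in J).
$$
Expanding the power shows that $\zeta_i*c^a$ is congruent modulo $p^a$ to a $\bar\Z_p$-linear combination of vectors
$$
\bigl(\zeta_i\eta_{l_1}^{-1}\cdots\eta_{l_b}^{-1}\bigr)*c^{a-b}\qquad(1\le b\le a).
$$
Consider one of these. The number $\alpha_i\phi_{l_1}(\gamma)\cdots\phi_{l_b}(\gamma)$ is a product of at most $S-a+b$ conjugates of $\gamma$. So it equals some $\alpha_{i'}$ with $(i',a-b)\in\calA$. Clearly $i'\sim i$. Since $\mu_n$ meets $1+p^\delta\bar\Z_p$ trivially, we have $\zeta_{i'}=\zeta_i\eta_{l_1}^{-1}\cdots\eta_{l_b}^{-1}$. The vector is therefore $\zeta_{i'}*c^{a-b}$, and (H3) follows.

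\medskip
\emph{Conclusion.}
Apply Theorem~\ref{thineq}. We have $\|c^a\|\le\sqrt n\,(p/2)^a$ and $n/m\le2$. Using~\eqref{emean} and dividing by $W$, we obtain
$$
\frac{S\log2}{2(d+2)}\le\frac12\log n+W(\log n+2+2\log2)+2WS\height(\gamma).
$$
The left side exceeds $S/(3(d+2))$. As $W\le1/10$, the first two terms on the right add up to at most $\logast n\le S/(6(d+2))$. Hence
$$
1\le12(d+2)W\height(\gamma)\le36dW\height(\gamma).
$$
Together with~\eqref{eW} this gives~\eqref{edelta}.
\end{proof}

We now prove Theorem~\ref{thord}. We may assume that $\nu_\gerp(\gamma^n-1)>0$, so that $\gamma$ is a $\gerp$-adic unit. Let $w$ be the number of roots of unity in the group generated by the conjugates of $\gamma$. Then $\varphi(w)\le d!$, so $w\le2\varphi(w)^2\le2d^{2d}$. Let $e=\nu_\gerp(p)$, and let $p^s$ be the least power of $p$, with $s\ge0$, that exceeds $e/(p-1)$. Then $p^s\le2d$. Put
$$
\beta=\gamma^{wp^s}.
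$$
The conjugates of $\beta$ generate a torsion-free group. By~\eqref{elow},
$$
\max\{1,\height(\beta)\}\le4d^{2d+1}\height(\gamma).
$$

Let $n_1$ be the order of $\gamma^w$ modulo $\gerp$. It divides both $n$ and $\norm\gerp-1$, and it is also the order of $\beta$. For $x\equiv1\pmod\gerp$ the binomial theorem gives
$$
\nu_\gerp(x^p-1)\ge\min\bigl\{p\,\nu_\gerp(x-1),\ e+\nu_\gerp(x-1)\bigr\}.
$$
Iterating from $x=\gamma^{wn_1}$, we find $\nu_\gerp(\beta^{n_1}-1)\ge\min\{p^s,e+1\}>e/(p-1)$. In this range the $\gerp$-adic logarithm is an isometry, so
$$
\nu_\gerp(\gamma^n-1)\le\nu_\gerp(\beta^n-1)=\nu_\gerp(\beta^{n_1}-1)+\nu_\gerp(n).
$$
Finally, Proposition~\ref{pcore} for $\beta\in\Q(\gamma)$ yields
$$
\nu_\gerp(\beta^{n_1}-1)\le4d^{2d+1}(160d\logast n_1)^{d+2}\height(\gamma)\le(320d^3\logast n_1)^{d+2}\height(\gamma).
$$
Since $n_1\le\min\{n,\norm\gerp\}$, the theorem is proved.

\section{Cyclotomic values and primitive divisors}
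\label{scyc}

Let $\Phi_n$ be the $n$th cyclotomic polynomial. The facts below originate with Schinzel \cite{Sc74}. We quote them from \cite[Propositions~8.1 and~8.2]{BGH22}; the numerical estimates there are derived from Bilu and Luca \cite{BL21}.

\begin{proposition}
\label{pcyc}
Let $\gamma$ be a non-zero algebraic number of degree $d$, not a root of unity, and let $\gerp$ be a prime of $\Q(\gamma)$.
\begin{enumerate}
\item\label{ih}
$\bigl|\height(\Phi_n(\gamma))-\varphi(n)\height(\gamma)\bigr|\le2^{\omega(n)}\log(\pi n)$.

\item\label{ia}
In every complex embedding, $\log|\Phi_n(\gamma)|\ge-10^{14}d^5\height(\gamma)2^{\omega(n)}\logast n$.

\item\label{inp}
If $n\ge2^{d+1}$ and $\gerp$ is not a primitive divisor of $\gamma^n-1$, then $\nu_\gerp(\Phi_n(\gamma))\le\nu_\gerp(n)$.

\item\label{ip}
If $\gerp$ is a primitive divisor of $\gamma^n-1$, then $\nu_\gerp(\Phi_n(\gamma))=\nu_\gerp(\gamma^n-1)$ and $\norm\gerp\equiv1\pmod n$. If, moreover, $\gamma$ has degree $2$ and norm $1$, then $p\equiv\pm1\pmod n$.
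\end{enumerate}
\end{proposition}

\section{Proof of Theorem~\ref{thrad}}
\label{srad}

In this section and the next, $n\ge\exp(1000d^2)$ and $\Lambda=320d^3\log n$. Put
$$
\Sigma_{\mathrm{prim}}=\sum_\gerp\nu_\gerp(\gamma^n-1)\log\norm\gerp,
$$
where $\gerp$ runs over the primitive divisors of $\gamma^n-1$.

Apply~\eqref{eheight} to $\Phi_n(\gamma)$. By item~\ref{inp} of Proposition~\ref{pcyc}, the non-primitive primes contribute at most $d\log n$. The other items give
$$
\frac{\Sigma_{\mathrm{prim}}}d\ge\varphi(n)\height(\gamma)-2^{\omega(n)}\log(\pi n)-\log n-10^{14}d^5\height(\gamma)2^{\omega(n)}\log n.
$$
In view of~\eqref{elow}, the right side is at least
$$
\height(\gamma)\bigl(\varphi(n)-2\cdot10^{14}d^52^{\omega(n)}\log n\bigr).
$$
In our range, \eqref{earith} gives $2^{\omega(n)}\le n^{1/4}$ and $\varphi(n)\ge2n^{1/2}$. We also have $2\cdot10^{14}d^5\log n\le n^{1/4}$. Therefore
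$$
\Sigma_{\mathrm{prim}}\ge\frac d2\varphi(n)\height(\gamma).
$$

A primitive divisor satisfies $\nu_\gerp(n)=0$. So Theorem~\ref{thord} gives
$$
\Sigma_{\mathrm{prim}}\le\Lambda^{d+2}\height(\gamma)\sum_\gerp\log\norm\gerp.
$$
Comparing the two bounds proves Theorem~\ref{thrad}.

\section{Proof of Theorem~\ref{thmain} and Corollary~\ref{cseq}}
\label{smain}

We first check that
\begin{equation}
\label{esmall}
d^{\omega(n)}\Lambda^{d+4}\le n.
\end{equation}
Put $\ell=\log n\ge1000d^2$. Since $\log\ell\ge2\log d$, estimate~\eqref{earith} gives $d^{\omega(n)}\le n^{0.7}$. Moreover, $\Lambda\le\ell^{5/2}$ and $d+4\le\sqrt\ell/6$. Hence $(d+4)\log\Lambda\le\frac5{12}\sqrt\ell\log\ell\le0.3\ell$, and~\eqref{esmall} follows.

\begin{lemma}
\label{lcount}
Suppose that the rational primes below the primitive divisors of $\gamma^n-1$ lie in at most $\rho$ residue classes modulo $n$, where $1\le\rho\le2d^{\omega(n)+1}$. Then one of these primes is at least
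$$
x=\frac{2dn^2}{\rho\Lambda^{d+4}}.
$$
\end{lemma}

\begin{proof}
We have $n\le x\le n^2$, the first inequality by~\eqref{esmall}. Suppose that all the primes in question are less than $x$. Then there are at most
$$
\rho\Bigl(\frac xn+1\Bigr)\le\frac{4dn}{\Lambda^{d+4}}
$$
of them. The primes of $K$ above any one of them contribute at most $d\log x\le2d\log n$ to the sum in Theorem~\ref{thrad}. Hence
$$
\frac{d\,\varphi(n)}{2\Lambda^{d+2}}\le\frac{8d^2n\log n}{\Lambda^{d+4}}.
$$
By~\eqref{earith} this implies $\Lambda^2\le32d\log n\log\log n$, which is false.
\end{proof}

If $p$ lies below a primitive divisor, then $p^f\equiv1\pmod n$ for some $f\le d$. The group $(\Z/n\Z)^\times$ is a product of at most $\omega(n)$ cyclic groups and a group of order at most $2$. So, for each $f$, this congruence has at most $2f^{\omega(n)}$ solutions modulo $n$. Lemma~\ref{lcount} with $\rho=2d^{\omega(n)+1}$ proves Theorem~\ref{thmain}.

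We turn to Corollary~\ref{cseq}. The $n$th term of a Lucas or Lehmer sequence is a rational integer of the form
$$
u_n=\frac{\alpha^n-\beta^n}{\alpha^e-\beta^e}=\beta^{n-e}\,\frac{\gamma^n-1}{\gamma^e-1},\qquad\gamma=\frac\alpha\beta,\quad e\in\{1,2\}.
$$
Here $\alpha,\beta$ are algebraic integers, $\gamma+\gamma^{-1}\in\Q$, and non-degeneracy means that $\gamma$ is not a root of unity. Thus $\gamma$ is rational, or quadratic of norm $1$. The rational prime below a primitive divisor of $\gamma^n-1$ divides $u_n$. By item~\ref{ip} of Proposition~\ref{pcyc}, it is congruent to $\pm1$ modulo $n$. Lemma~\ref{lcount} with $\rho=2$ and $d\le2$ gives item~\ref{ilucas}.

For item~\ref{ipierce}, apply Theorem~\ref{thmain} to $\gamma_1$, whose degree is at most $d$. All the $\gamma_i$ are algebraic integers, so the resulting prime divides $\prod_i(\gamma_i^n-1)$.

\end{document}
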